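\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\tO}{\tilde O}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{Polylog-Competitive Transshipment in Unknown Networks,\\ up to an Additive $n^{o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every network $G$, approximate transshipment, approximate shortest paths, minimum spanning tree and minimum cut require $\tilde\Omega(\SQ(G))$ CONGEST rounds, where $\SQ(G)$ is the shortcut quality. Whether a single algorithm can meet this bound without being told the topology is the question of \emph{universal optimality}. The best published general upper bound in terms of this parameter is $\poly(\SQ(G))\cdot n^{o(1)}$.

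We solve all four problems in $\tO(\SQ(G)+n^{1/\log\log n})$ rounds. This is optimal up to polylogarithmic factors on every network whose optimum is at least $n^{1/\log\log n}$. On all other networks we are within a factor $2^{O(\sqrt{\log n})}$ of the optimum, which matches the best bound known for expanders.

The main tool is a deterministic reduction, with polylogarithmic overhead, from routing in an arbitrary unknown network to routing in expanders. It shows that expander routing is the only remaining obstacle to universal optimality. It also gives deterministic $\SQ(G)\cdot n^{o(1)}$-round algorithms for the first three problems.
\end{abstract}

\section{Introduction}

Consider a network $G=(V,E)$ of $n$ processors that exchange $O(\log n)$-bit messages with their neighbors in synchronous rounds (the CONGEST model). Edges have weights, and nodes have supplies or demands of one commodity. \emph{Transshipment} asks for a cheapest flow that meets the demands, and contains shortest paths as a special case. How many rounds does it take on this particular network? Garay, Kutten and Peleg~\cite{GKP} asked whether global network problems have \emph{universally optimal} algorithms. In the formalization of~\cite{HWZ21}, such an algorithm is within a polylogarithmic factor, on every $G$, of the best algorithm designed for $G$.

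Much of an answer is in place. Haeupler, Wajc and Zuzic~\cite{HWZ21} proved that on every $G$, approximate shortest paths, minimum spanning tree (MST) and minimum cut need $\tilde\Omega(\SQ(G))$ rounds. Here $\SQ(G)$ is the shortcut quality of Ghaffari and Haeupler~\cite{GH16}. On the algorithmic side, boosting~\cite{She17b,BKKL,Zuz} reduces $(1+\eps)$-transshipment to crude dual approximation. Rozho\v{n} et al.~\cite{RGH} build such approximators from a few simple communication steps, chiefly part-wise aggregation. What is missing is a way to perform these steps in about $\SQ(G)$ rounds. For aggregation this is known if the nodes are given the whole topology~\cite{HWZ21}. Otherwise, the best general bound in terms of $\SQ(G)$ is $\poly(\SQ(G))\cdot n^{o(1)}$~\cite{HRG}.

We make the dependence on $\SQ(G)$ linear, and the subpolynomial overhead additive.

\begin{theorem}\label{thm:main}
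There are randomized CONGEST algorithms, with no prior knowledge of the topology, that with high probability compute an MST and an exact minimum cut in
\[
T=\tO\big(\SQ(G)+n^{1/\log\log n}\big)
\]
rounds, and a $(1+\eps)$-approximate transshipment solution and shortest-path tree in $\eps^{-2}T$ rounds. The same holds with $T=\SQ(G)\cdot 2^{O(\sqrt{\log n})}$.
\end{theorem}

\begin{example}
The shortcut quality is at least the hop diameter $D$. So for fixed $\eps$, Theorem~\ref{thm:main} is optimal up to polylogarithmic factors on every network with $D\ge n^{1/\log\log n}$, whatever its structure.
\end{example}

\begin{example}
Suppose senders $s_i$ each have one message for receivers $t_i$, and the best choice of paths has congestion and dilation $Q$. No protocol finishes in fewer than $\tilde\Omega(Q)$ rounds, even with network coding and full knowledge of $G$ and the pairs~\cite{HWZ20,HWZ21}. We finish in $\tO(Q+D+n^{1/\log\log n})$ rounds when each node knows only its own pairs (Theorem~\ref{thm:pairing}). This guarantee holds for each instance separately.
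\end{example}

We do not remove the additive term, so polylogarithmic competitiveness stays open for networks of very small shortcut quality. We do reduce that question to one about expanders. The reduction is deterministic, which has a second consequence.

\begin{theorem}\label{thm:second}
\begin{enumerate}
\item[(a)] Suppose permutation routing takes $\rho\ge1$ rounds on all graphs of size $\poly(n)$ whose degree and inverse conductance are $\tO(1)$. Then Theorem~\ref{thm:main} holds with $T=\tO(\rho\cdot \SQ(G))$.
\item[(b)] For MST, transshipment and shortest paths, Theorem~\ref{thm:main} holds with deterministic algorithms and $T=\SQ(G)\cdot n^{o(1)}$.
\end{enumerate}
\end{theorem}

\textbf{Approach.} Suppose some pairs of tokens can be joined by paths of congestion and dilation $h$. We gather the tokens into bundles of size $h$. Between bundles, the unknown paths scale down to a fractional flow of congestion $1$. We then grow a virtual graph on the bundles. If an expander decomposition of this graph separates most pairs, the unknown paths certify a large \emph{single-commodity} flow between different clusters. We find such a flow in $\tO(h)$ rounds and add it as a matching. An entropy argument shows that this happens only $\tO(1)$ times.

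It remains to route inside the clusters. A virtual edge has latency $\tO(h)$, but by pipelining it carries $h$ words in that time. With this bandwidth, expander routing takes only $\tO(2^{O(\log n/\log h)})$ virtual rounds. That is polylogarithmic once $h\ge n^{1/\log\log n}$.

\medskip
\textbf{Comparison with Haeupler, R\"acke and Ghaffari~\cite{HRG}.} This is the closest earlier work. It constructs a hop-constrained \emph{oblivious} routing from a hierarchy of hop-constrained expander decompositions, in $\poly(h)\cdot n^{o(1)}$ rounds. Their structure serves all demands at once, while ours is rebuilt for each demand. In exchange, we need no hierarchy in $G$, so losses in length and congestion do not compound. Earlier near-optimal shortcut constructions without knowledge of the topology were for special families, such as graphs excluding dense minors~\cite{GH21}. Deterministic universal optimality was obtained for known topologies in~\cite{HPR}.

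\medskip
\textbf{Origins of the tools.} The virtual graph is grown by a cut-matching game~\cite{KRV} with the entropy potential of~\cite{KKOV}. Expander decompositions also serve as the cut player in~\cite{HHG}. Our flow algorithm uses a variant of Sherman's area-convex regularizer~\cite{She17a} (see also~\cite{CST}), followed by Cohen's rounding~\cite{Coh} with long trails cut into pieces. The algorithms of~\cite{HHS} round in a similar way and give stronger guarantees on length-constrained flows, but take $\poly(h)$ rounds. Our expander routing adapts the random hierarchy of Ghaffari, Kuhn and Su~\cite{GKS} and Ghaffari and Li~\cite{GL} to large bandwidth.

\medskip
\textbf{Organization of the paper.} Section~\ref{sec:prelim} fixes notation and states the flow algorithm. Section~\ref{sec:framework} gives the reduction, and Section~\ref{sec:apps} derives Theorems~\ref{thm:main} and~\ref{thm:second} from it. Appendix~\ref{app:flow} analyzes the flow algorithm. Appendix~\ref{app:euler} supplies the Eulerian orientations required by~\cite{RGH}.

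\section{Preliminaries}\label{sec:prelim}

\textbf{Model and notation.} The network $G$ is connected and undirected, with $n\ge2$ nodes and hop diameter $D$. A \emph{word} has $O(\log n)$ bits. Nodes have distinct one-word identifiers and know $n$. Local computation is free. Weights and demands are polynomially bounded integers. An algorithm has \emph{bandwidth $b$} if it sends $O(b)$ words per edge and round, so CONGEST has bandwidth $1$. We first build a BFS tree in $O(D)$ rounds, which provides global sums and a $2$-approximation of $D$. The notations $\tO$ and $\tilde\Omega$ hide factors $\poly(\log n)$, and ``w.h.p.'' means with probability $1-n^{-c}$ for any desired constant $c$. In these conventions $n$ always refers to $G$, even when we work on another graph.

\medskip
\textbf{Shortcuts and aggregation.} Let $P_1,P_2,\ldots$ be disjoint node sets that induce connected subgraphs. A \emph{shortcut} assigns an edge set $H_i$ to each $P_i$. It has quality $c+d$ if every edge lies in at most $c$ of the sets $H_i$, and any two nodes of $P_i$ are within distance $d$ in $G[P_i]\cup H_i$. The parameter $\SQ=\SQ(G)$ is the least quality that is achievable for every such family. Taking $P_1=V$ shows $D\le\SQ$.

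In \emph{part-wise aggregation}, each node knows its incident edges in a subgraph of $G$ and holds one word. It must learn the aggregate of the words in its component under a given commutative and associative operator.

\begin{definition}[Pairing task]
The nodes hold at most $\poly(n)$ \emph{tokens}, each consisting of a one-word key and a one-word message. Every key that occurs is carried by exactly two tokens, which form a \emph{pair}. A pair is \emph{served} when each of its two holders has learned the other token's message. The task is to serve all pairs. Its \emph{quality} is the least $Q$ for which the pairs can be joined by paths of at most $Q$ edges, with every edge on at most $Q$ paths.
\end{definition}

\textbf{Expanders.} The conductance of a graph is the minimum, over its nontrivial cuts, of the number of cut edges divided by the smaller of the two degree sums. We use the following results of Chang and Saranurak. We apply them to graphs with at most $\poly(n)$ nodes. In (i) we pad with isolated nodes, so that the failure probability is polynomially small in $n$.

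\begin{fact}[\cite{CS}]\label{fact:cs}
A \emph{$(\gamma,\psi)$-decomposition} removes at most a $\gamma$ fraction of the edges so that every remaining component, called a \emph{cluster}, is a single node or has conductance at least $\psi$. In CONGEST:
\begin{enumerate}
\item[(i)] One with $1/\psi=\poly(\gamma^{-1},\log n)$ can be found w.h.p.\ in $\poly(\gamma^{-1},\log n)$ rounds.
\item[(ii)] One with $1/\psi=\poly(\gamma^{-1})n^{o(1)}$ can be found deterministically in $\poly(\gamma^{-1})n^{o(1)}$ rounds.
\item[(iii)] In a graph of conductance $\psi$, if each node $v$ is the source and destination of $O(\deg v)$ messages, they can be delivered deterministically in $\poly(\psi^{-1})n^{o(1)}$ rounds.
\end{enumerate}
\end{fact}

A cluster has diameter $O(\psi^{-1}\log n)$. Within that many rounds it can elect a leader and number its nodes consecutively.

\medskip
\textbf{Short disjoint paths.} The following theorem is proved in Appendix~\ref{app:flow}. The linear dependence on $h$ is essential for our results.

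\begin{theorem}\label{thm:paths}
Let $N\ge1$ terminals, each red or blue, be hosted at nodes of $G$, possibly several per node. Let $h\ge1$ and $0<\eta\le1$, with $N,h,1/\eta\le\poly(n)$. Suppose there are red-to-blue walks of at most $h$ edges, with nonnegative weights summing to $F$, that load every edge (counting multiplicity) and every terminal by at most $1$.

A deterministic $\tO(h/\eta)$-round algorithm, which knows neither these walks nor $F$, finds a red--blue matching of size at least $F/2-\eta N$. It joins the matched terminals by red-to-blue walks of at most $2h$ edges that together use each edge at most once in each direction.
\end{theorem}

\section{A Reduction Framework for Routing}\label{sec:framework}

We show how to solve any pairing task given an oracle that serves only the pairs inside clusters of its own choice.

\begin{definition}[Cluster oracle]
The input is a possibly disconnected graph $X$ with at most $\poly(n)$ nodes and maximum degree $\tO(1)$, a parameter $\gamma$ with $1/\gamma=\tO(1)$, and a pairing task with at most $b$ tokens per node of $X$. A \emph{cluster oracle} runs on $X$ with bandwidth $b$ and gives each node a one-word label, such that:
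\begin{itemize}
\item (Few crossing edges) At most $\gamma|E(X)|$ edges join nodes with different labels.
\item (Service) Every pair whose holders have the same label is served.
\end{itemize}
We write $R(b)\ge1$ for a nonincreasing upper bound on its number of rounds.
\end{definition}

For instance, one can label the connected components and gather each component's tokens at a single node. This takes $O(|V(X)|)$ rounds. Section~\ref{sec:oracles} gives much faster oracles. The next lemma is the core of the paper.

\begin{lemma}\label{lem:half}
Consider a pairing task of quality $Q$ and an integer $h$ with $\max\{Q,D,2\}\le h\le\poly(n)$. Given $h$ and a cluster oracle, Algorithm~1 serves at least half of the pairs in $\tO(h\cdot R(h))$ rounds. Apart from the oracle, it is deterministic.
\end{lemma}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Serving half of $P$ pairs.}
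\begin{enumerate}
\item Group the tokens into $N=\lceil 2P/h\rceil$ bundles of at most $h$ tokens. Gather each bundle at a host node. If $N=1$, serve all pairs at the host and go to Step 4.
\item Let $X$ be the edgeless graph on the bundles, and let $\beta=O(\log n)$ be the number of bits in a label. Set $\eta=1/(96\beta)$, $I=\lfloor2\eta^{-1}\ln N\rfloor+1$ and $\gamma=\eta/(2I^2)$.
\item Repeat $I$ times:
\begin{enumerate}
\item Run the oracle on $X$ with all the tokens, parameter $\gamma$ and bandwidth $h$.
\item For each $j\le\beta$, color the bundles red or blue by bit $j$ of their labels. Apply Theorem~\ref{thm:paths} to these terminals with length bound $3h$ and error $\eta$.
\item Add the largest of these $\beta$ matchings to $X$.
\end{enumerate}
\item Return the tokens to their original holders, with any messages they have received.
\end{enumerate}
\end{minipage}}
\end{center}

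\begin{proof}
\emph{Bundling.} Number the tokens in a preorder of the BFS tree, in $O(D)$ rounds. Bundles are consecutive runs of $h$ numbers. The host of a bundle is the lowest common ancestor of its holders. The tokens in a subtree form an interval, so at most two bundles have tokens both inside and outside it. Hence at most $2h$ tokens cross any tree edge. Let the $p$-th token of each bundle move from depth $i$ to depth $i-1$ at time $p+h-i$, until it reaches its host. At most two tokens use an edge at a time, so Steps 1 and 4 take $O(h)$ rounds.

Take paths that witness quality $Q$ and extend them by these tree paths. Every pair now has a \emph{witness walk} between the hosts of its bundles. Each has at most $Q+2D\le3h$ edges, and together they traverse each edge at most $Q+2h\le3h$ times. We may assume $N\ge2$, and then $2P>h(N-1)$ gives $P\ge hN/4$.

\emph{Running time.} The graph $X$ is the simple graph underlying at most $I=O(\log^2n)$ matchings. Each matching is realized by walks of at most $6h$ edges that use each edge at most once per direction. By pipelining, $O(h)$ words can be sent both ways along all walks of one matching in $O(h)$ rounds. So one round of bandwidth $h$ on $X$ costs $O(Ih)$ rounds on $G$. Steps 3(b) and 3(c) cost $\tO(h)$ rounds. The total is $\tO(hR(h))$.

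\emph{The matchings are large.} If in some iteration at least $P/2$ pairs have equal labels, the oracle serves them and we are done. Suppose for contradiction that this never happens. Then in every iteration some bit separates at least $P/(2\beta)$ pairs. Give their witness walks weight $1/(3h)$ each. Every edge and every bundle has load at most $1$, and the total weight is
\[
F\ge \frac{P}{6\beta h}\ge\frac{N}{24\beta}=4\eta N .
\]
By Theorem~\ref{thm:paths}, the added matching has at least $\eta N$ edges. Each of them joins bundles with different labels.

\emph{The entropy grows.} For the analysis, give each bundle $a$ a probability distribution $p_a$ on the bundles, initially the point mass at $a$. When a matching is added, replace both $p_a$ and $p_{a'}$ by their average for each of its edges $\{a,a'\}$. The sum of the Shannon entropies of the $p_a$ starts at $0$ and never exceeds $N\ln N$.

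Fix an iteration and its labeling. Let $\lambda_a$ be the mass that $p_a$ puts on bundles whose label differs from that of $a$. Replay the earlier matchings with this labeling held fixed. Initially all $\lambda_a$ are zero. An edge with equal labels preserves $\lambda_a+\lambda_{a'}$. A crossing edge increases each of $\lambda_a$ and $\lambda_{a'}$ by at most $1/2$. The graph $X$ has at most $\gamma IN/2$ crossing edges, and each occurs in at most $I$ matchings. So at the start of the iteration
\[
\sum_a\lambda_a\le\gamma I^2N/2=\eta N/4 .
\]
Let $\{a,a'\}$ be an edge of the new matching, and let $\tau$ be the total variation distance between $p_a$ and $p_{a'}$. Comparing their masses on the label class of $a$ gives $\tau\ge1-\lambda_a-\lambda_{a'}$. Write $q=(p_a+p_{a'})/2$. By Pinsker's inequality, averaging increases the sum of the two entropies by
\[
\mathrm{KL}(p_a\|q)+\mathrm{KL}(p_{a'}\|q)\ \ge\ \tau^2\ \ge\ 2\tau-1\ \ge\ 1-2\lambda_a-2\lambda_{a'} .
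\]
Summing over the matching, each iteration gains at least $\eta N-\eta N/2=\eta N/2$. After $I$ iterations the total entropy exceeds $N\ln N$, a contradiction.
\end{proof}

\textbf{Guessing the quality.} The running time of Algorithm~1 relies on $h\ge D$ but not on $h\ge Q$, so we can search for $h$ by doubling.

\begin{corollary}\label{cor:reduction}
For any integer $2\le k\le\poly(n)$, a pairing task of unknown quality $Q$ can be solved in $\tO((Q+D+k)\cdot R(k))$ rounds.
\end{corollary}
\begin{proof}
Start with $h=\Theta(D+k)$ such that $h\ge\max\{D,k\}$. Run Algorithm~1 $\Theta(\log n)$ times, discarding the served pairs after each run. Discarding pairs does not increase the quality. Use the BFS tree to test whether any pair remains, and if so, double $h$ and repeat. By Lemma~\ref{lem:half}, the first guess with $h\ge Q$ serves all pairs.
\end{proof}

\section{Applications}\label{sec:apps}

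We first construct cluster oracles (Section~\ref{sec:oracles}). We then reduce the optimization problems to pairing tasks (Section~\ref{sec:opt}).

\subsection{Oracles via expander routing}\label{sec:oracles}

Consider a cluster with $N$ nodes numbered from $0$. Let $s=\lfloor\log_2N\rfloor$, and call the nodes $0,\ldots,2^s-1$ \emph{addresses}.

\begin{lemma}\label{lem:wide}
Suppose the maximum degree and inverse conductance of the cluster are $\tO(1)$. Let $2\le b\le\poly(n)$ and $b'=\tO(b)$. Each node holds at most $b'$ tokens, each destined for an address, and each address is the destination of at most $b'$ tokens. With bandwidth $b$, the tokens can be delivered w.h.p.\ in $\tO(2^{O(\log n/\log b)})$ rounds.
\end{lemma}
\begin{proof}
Let $g=\lfloor\log_2b\rfloor$ and $L=\lceil s/g\rceil$. A \emph{level-$i$ block} is a maximal set of addresses that agree on their first $\min\{ig,s\}$ bits. There is one block of level $0$, and the blocks of level $L$ are singletons. Each block splits into at most $b$ equal blocks of the next level. For a large constant $C$, set $r_i=8^{L-i}(b'+\lceil Cb\log n\rceil)$.

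At level $i$, every address owns $r_i$ \emph{links}, which are walks starting at that address. Links and tokens are called \emph{items}. The \emph{home} of an item is its owner or destination. Its \emph{position} is its far end or current node. We maintain two invariants:
\begin{enumerate}
\item The positions of all items are independent, and each is uniform in the level-$i$ block of the item's home.
\item Each level-$i$ link is a concatenation of $2^i$ level-$0$ links, and no level-$0$ link is used twice among them.
\end{enumerate}

\emph{Level $0$.} Let $\Delta=\tO(1)$ bound the degrees, and consider the lazy random walk that takes each incident edge with probability $1/(2\Delta)$. It is doubly stochastic. By Cheeger's inequality, an epoch of $\tO(1)$ steps brings it within any desired inverse polynomial distance of uniform. Every item walks independently until one of its epochs ends at an address. More than half of the nodes are addresses, so $O(\log n)$ epochs suffice w.h.p. There are $\poly(n)$ items, so by a coupling we may treat the positions as exactly uniform.

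Each node starts at most $2r_0$ walks. By double stochasticity and a Chernoff bound, w.h.p.\ at most $4r_0$ active walks are at any node in any step. So the walks take $\tO(r_0/b)=\tO(8^L)$ rounds. Nodes record the walks and can replay them in either direction. By the second invariant, sending $O(1)$ words along all level-$i$ links takes $2^i$ replays. In particular, the two ends of each link can learn each other's numbers.

\emph{From level $i$ to level $i+1$.} All tokens and the first $r_{i+1}$ links of each address are \emph{requests}. The other $7r_{i+1}$ links of an address are its \emph{offers}. Fix an address $w$, its level-$i$ block $K$, and a level-$(i+1)$ block $K'\subseteq K$. Let $\mu=r_{i+1}|K'|/|K|\ge C\log n$. The number of requests with position $w$ and home in $K'$ has mean at most $2\mu$. The number of offers of $w$ with position in $K'$ has mean $7\mu$. By Chernoff bounds, w.h.p.\ the first number is at most $4\mu$ and the second is at least $4\mu$, for all $w$ and $K'$.

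Node $w$ assigns a distinct such offer to each such request. It does so by a fixed rule that sees only the level-$(i+1)$ block of each offer's position. Tokens travel along their offers, and requesting links are extended by theirs. The extended links are the links of level $i+1$, so the second invariant is preserved.

For the first invariant, condition on the positions of all requests and on the level-$(i+1)$ blocks of the positions of all offers. These data determine both the assignment and whether it succeeds. Given them, the positions of the offers are independent and uniform in their blocks. Distinct requests receive distinct offers, so the invariant holds conditioned on success.

At level $L$ every token is at its destination. The total time is $\tO(16^L)$, and $L=O(1+\log n/\log b)$.
\end{proof}

\begin{theorem}\label{thm:pairing}
A pairing task of unknown quality $Q$ can be solved:
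\begin{enumerate}
\item[(a)] w.h.p.\ in $\tO\big((Q+D+k)\cdot2^{O(\log n/\log k)}\big)$ rounds, for any integer $2\le k\le \poly(n)$;
\item[(b)] deterministically in $(Q+D)\cdot n^{o(1)}$ rounds;
\item[(c)] w.h.p.\ in $\tO((Q+D)\rho)$ rounds, under the hypothesis of Theorem~\ref{thm:second}(a).
\end{enumerate}
In (a), taking $k=\lceil n^{1/\log\log n}\rceil$ gives $\tO(Q+D+n^{1/\log\log n})$, and taking $k=\lceil2^{\sqrt{\log n}}\rceil$ gives $(Q+D)\cdot2^{O(\sqrt{\log n})}$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:reduction}, it suffices to construct cluster oracles. Each oracle computes a $(\gamma,\psi)$-decomposition of $X$ and labels every node by the leader of its cluster. Only removed edges can cross. It remains to serve the pairs inside each cluster.

For (a), use Fact~\ref{fact:cs}(i). The leader broadcasts a $\Theta(\log n)$-wise independent hash function from keys to addresses. An address is assigned at most $2b$ keys in expectation, and $O(b+\log n)$ keys w.h.p. Send every token to the address of its key by Lemma~\ref{lem:wide}. Tokens with equal keys swap messages, and all tokens retrace their routes. Thus $R(b)=\tO(2^{O(\log n/\log b)})$.

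For (b), use Fact~\ref{fact:cs}(ii). Pad every node to exactly $b$ tokens with dummies. Sort the cluster's tokens by key with a sorting network of depth $O(\log^2n)$ on its nodes, in which a comparator merges two lists of $b$ tokens and splits the result in half. One layer consists of $b$ instances of permutation routing. Bandwidth $b$ lets us run these in parallel using Fact~\ref{fact:cs}(iii). After sorting, tokens with equal keys are at the same node or at consecutive nodes. Two more routing instances let them swap messages, and then we undo the sort. Thus $R(b)=n^{o(1)}$.

For (c), use Fact~\ref{fact:cs}(i) and sort as in (b) with the assumed routing algorithm.
\end{proof}

\textbf{Remark.} A permutation on an expander is a pairing task of quality $\tO(1)$~\cite{LR}. Hence all pairing tasks can be solved in $\tO(Q+D)$ rounds if and only if expander routing can be done in $\tO(1)$ rounds.

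\subsection{Optimization via pairing tasks}\label{sec:opt}

We use standard \emph{list contraction}~\cite{CV}. A list is a path or cycle of elements, each hosted by a node. Each connection between adjacent elements has an identifier known to both. One round of communication on the lists is then a pairing task, with these identifiers as keys. In $O(\log^*n)$ such rounds we deterministically find a maximal independent set among the elements that are not path ends~\cite{CV,Lin}, and we splice these elements out. We stop when a cycle has at most two elements, or a path has only its ends. This takes $O(\log n)$ repetitions. By passing values to the surviving neighbors and then undoing the splices, every element learns an aggregate and a consistent direction of its list. In total we solve $\tO(1)$ pairing tasks, each between consecutive surviving elements.

A reduction from parts to pairs appears in~\cite{HWZ21}. We give a short deterministic one using Euler tours~\cite{TV}.

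\begin{lemma}\label{lem:pa}
Part-wise aggregation and MST reduce deterministically to $\tO(1)$ pairing tasks of quality $O(\SQ)$ and $\tO(1)$ further rounds.
\end{lemma}
\begin{proof}
First suppose the subgraph is a forest. Replace each of its edges by two opposite arcs, each hosted at its tail. Let $(u,v)$ be followed by $(v,w)$, where $w$ comes after $u$ in a cyclic order of the forest neighbors of $v$. The arcs of each tree form one cycle. Each non-isolated node places its value on one of its arcs, and list contraction computes the aggregates.

To bound the quality, root every tree. The surviving arcs cut the cycles into arc-disjoint walks, and each pair consists of the two ends of one walk. The directed tree path between these ends uses only arcs of that walk. Deleting its highest node leaves an ascending piece and a descending piece, either of which may be empty. If $v$ lies on the ascending piece, then the arc from $v$ to its parent belongs to the walk. So the ascending pieces of all pairs are node-disjoint, and likewise the descending pieces. Replace the pieces by paths in shortcuts for these two families, and restore the edges at the highest nodes. This shows that the quality is at most $2\,\SQ+4$.

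For a general subgraph, first build a spanning forest by Bor\r{u}vka's algorithm. In each of its $O(\log n)$ phases, every current tree uses forest aggregation to learn its least identifier and then its least outgoing edge. Ordering the edges by weight, with ties broken by identifiers, gives the MST.
\end{proof}

\textbf{Application: transshipment, shortest paths and minimum cut.} An \emph{Eulerian orientation} instance is a graph with all degrees even. It consists of a subgraph of $G$ and $\tO(1)$ \emph{virtual nodes} with arbitrary incident edges. An edge at a virtual node is known to its real endpoint, or to everyone if it has none. The goal is to direct the edges so that in-degree equals out-degree at every node.

The next results are stated in their sources for the Minor-Aggregation model. A round of that model, even with $\tO(1)$ virtual nodes, reduces deterministically to $\tO(1)$ part-wise aggregations and CONGEST rounds~\cite{ZGY,GZ}.

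\begin{fact}\label{fact:ma}
A $(1+\eps)$-approximate transshipment solution and shortest-path tree can be computed deterministically with $\tO(\eps^{-2})$ Minor-Aggregation rounds and Eulerian orientations~\cite{RGH}. An exact minimum cut can be computed w.h.p.\ with $\tO(1)$ Minor-Aggregation rounds~\cite{GZ}.
\end{fact}

The remaining ingredient is proved in Appendix~\ref{app:euler}.

\begin{lemma}\label{lem:euler}
Eulerian orientation reduces w.h.p.\ to $\tO(1)$ pairing tasks of quality $\tO(\SQ)$. It reduces deterministically to $n^{o(1)}$ pairing tasks of quality $\SQ\cdot n^{o(1)}$. Both reductions use $\tO(D)$ further rounds.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:second}]
Reduce each problem to pairing tasks by Fact~\ref{fact:ma} and Lemmas~\ref{lem:pa} and~\ref{lem:euler}. Then apply the appropriate part of Theorem~\ref{thm:pairing}, recalling that $D\le\SQ$.
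\end{proof}

\textbf{Application: near-optimal shortcuts in every network.} The additive term affects only the time needed to find good routes. Their quality does not suffer from it.

\begin{corollary}
For any disjoint connected parts, a shortcut of quality $\tO(\SQ)$ can be constructed w.h.p.\ in $\tO(\SQ+n^{1/\log\log n})$ rounds.
\end{corollary}
\begin{proof}
We first find paths of congestion and dilation $\tO(Q+D)$ for a pairing task of quality $Q$. Let $k=\lceil n^{1/\log\log n}\rceil$. Run the doubling search from $h=\Theta(D)$, but give the oracle of Theorem~\ref{thm:pairing}(a) bandwidth $b=h\lceil k/h\rceil$. It takes $\tO(1)$ rounds on $X$, each costing $\tO(h+k)$ rounds on $G$.

An address is the destination of $O(h+\log n)$ tokens, so Lemma~\ref{lem:wide} can deliver $b/h$ copies of every token. Each copy crosses $\tO(1)$ edges of $X$, and each edge carries $\tO(b)$ copies. Every token independently keeps the route of one random copy. W.h.p.\ each edge of $X$ lies on $\tO(h)$ kept routes. In $G$, summed over all oracle calls and including the bundling paths, the routes have congestion and dilation $\tO(h)$ for the final guess $h=O(Q+D)$.

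Now apply this to the list contraction on Euler tours of spanning trees of the parts. Let $H_i$ be the union of the routes found for part $i$. Every element is joined to one of the last two survivors by $O(\log n)$ routes, and these two are joined to each other. Hence the shortcut has quality $\tO(\SQ)$.
\end{proof}

\textbf{Future work.} The main remaining question is whether expanders admit routing in polylogarithmically many rounds. By Theorem~\ref{thm:second}(a), a positive answer gives universal optimality on all networks. Separately, a deterministic cluster oracle with $R(b)=\tO(1)$ for some $b=n^{o(1)}$ would give a deterministic $\tO(\SQ)+n^{o(1)}$ bound for aggregation and MST.

\appendix

\section{Short Disjoint Paths in $\tO(h)$ Rounds}\label{app:flow}

We prove Theorem~\ref{thm:paths} by solving a capacitated transshipment problem in which imbalance is penalized, and then rounding the solution.

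\medskip
\textbf{Notation.} The arc set $A$ contains two opposite \emph{ordinary} arcs for each edge of $G$. It also contains a \emph{source} arc, with no tail, into the host of each red terminal, and a \emph{sink} arc, with no head, out of the host of each blue terminal. Let $M=\poly(n)$ be a known upper bound on $|A|$. The matrix $B\in\{-1,0,1\}^{V\times A}$ has $+1$ at the tail and $-1$ at the head of each arc. We write $v\in a$ if $v$ is an endpoint of $a$. The cost $c(a)$ is $1/(2h)$ on ordinary arcs, $-1$ on source arcs and $0$ on sink arcs. We minimize
\[
J(f)=\inner{c,f}+\norm{Bf}_1\qquad\text{over } f\in[0,1]^A .
\]
The walks assumed in Theorem~\ref{thm:paths} add up to a vector $f^*\in[0,1]^A$ with
\begin{equation}\label{eq:witness}
Bf^*=0,\qquad \inner{c,f^*}\le-F/2,\qquad \norm{f^*}_1\le(h+2)F\le3hN .
\end{equation}

\subsection{Solving the fractional problem}

As in the booster of~\cite{Zuz}, the flow is an exponential function of the accumulated potentials, and the potentials respond to the residual demand. Plain multiplicative weights would give a bound quadratic in $h$. We avoid this by making each new flow and potential respond to \emph{each other}. The analysis is then a be-the-leader argument~\cite{KV} with Sherman's regularizer~\cite{She17a}. The entropy is left unnormalized, so no global sums are needed.

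\begin{lemma}\label{lem:frac}
For any positive integer $T\le\poly(n)$, a deterministic $O(T\log n)$-round algorithm computes $\bar f\in[0,1]^A$ such that every $f^*\in[0,1]^A$ with $Bf^*=0$ satisfies
\[
J(\bar f)\le\inner{c,f^*}+\frac{17+16\norm{f^*}_1\ln M}{T}.
\]
\end{lemma}
\begin{proof}
Write $d_f(v)=\sum_{a\ni v}f(a)$, and let $\mathrm{clip}$ be the projection onto $[-1,1]$. Start with $U_0=0\in\mathbb R^A$ and $S_0=0\in\mathbb R^V$. In step $t=1,\ldots,T$, define the maps
\begin{align*}
\mathsf{flow}_t(\phi)(a)&=\min\Big\{1,\ \frac1M\exp\Big(-\frac1{16}\Big[(U_{t-1}+c+B^\top\phi)(a)+\frac12\sum_{v\in a}\phi(v)^2\Big]\Big)\Big\},\\
\mathsf{pot}_t(f)(v)&=\mathrm{clip}\Big(\frac{(S_{t-1}+Bf)(v)}{d_f(v)}\Big).
\end{align*}
Let $\delta=1/(8MT^2)$. We find $\phi_t\in[-1,1]^V$ such that $f_t=\mathsf{flow}_t(\phi_t)$ satisfies $\norm{\phi_t-\mathsf{pot}_t(f_t)}_\infty\le\delta$. We then set
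\[
U_t=U_{t-1}+c+B^\top\phi_t,\qquad S_t=S_{t-1}+Bf_t .
\]
The output is $\bar f=\frac1T\sum_tf_t$.

\emph{Implementing a step.} We claim that $\mathsf{pot}_t\circ\mathsf{flow}_t$ is a $\frac12$-contraction of $[-1,1]^V$ in $\ell_\infty$. An arc has at most two endpoints. So changing $\phi$ by $\theta$ in $\ell_\infty$ changes the square bracket by at most $4\theta$, and each $\ln f(a)$ by at most $\theta/4$.

Next, let $\ln f$ move along a segment at unit $\ell_\infty$ speed. Both $(Bf)(v)$ and $d_f(v)$ change at rate at most $d_f(v)$. Hence the quotient $w$ inside the clip changes at rate at most $1+|w|$, and $\mathrm{clip}(w)$ changes at rate at most $2$. This proves the claim.

We therefore obtain $\phi_t$ by $O(\log n)$ iterations of the contraction, rounding each iterate to $O(\log n)$ bits. An iteration takes one round, in which nodes send their potentials to their neighbors. Nothing else is sent, since both endpoints of an arc can derive its values of $U_t$ and $f_t$ from the potentials.

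\emph{The potential function.} On $[0,1]^A\times[-1,1]^V$, with $0\ln0=0$, define
\begin{align*}
\omega(f,\phi)&=16\sum_af(a)\big(\ln(Mf(a))-1\big)+\frac12\sum_vd_f(v)\phi(v)^2,\\
\Psi_t(f,\phi)&=-\inner{U_t,f}+\inner{S_t,\phi}-\omega(f,\phi).
\end{align*}
The function $\omega$ is jointly convex. Indeed, in a direction $(x,y)$, arc $a$ contributes to its second derivative the amount
\[
\frac{16x(a)^2}{f(a)}+\sum_{v\in a}\Big(2\phi(v)x(a)y(v)+f(a)y(v)^2\Big)\ \ge\ \Big(16-\sum_{v\in a}\phi(v)^2\Big)\frac{x(a)^2}{f(a)}\ \ge\ 0 .
\]
So $\Psi_t$ is concave. Differentiating coordinatewise shows that $f_t$ maximizes $\Psi_t(\cdot,\phi_t)$, and that $\phi'=\mathsf{pot}_t(f_t)$ maximizes $\Psi_t(f_t,\cdot)$.

Let $g$ and $g'$ be the gradients of $\Psi_t(f_t,\cdot)$ at $\phi_t$ and $\phi'$. Since $\norm{d_{f_t}}_1\le2M$ and $\norm{S_t}_1\le2MT$, we have $\norm{g'}_1\le4MT$ and $\norm{g-g'}_1\le2M\delta$. By concavity and the two optimality conditions, every $(f,\phi)$ satisfies
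\begin{align*}
\Psi_t(f,\phi)-\Psi_t(f_t,\phi_t)&\le\inner{g,\phi-\phi_t}\\
&=\inner{g',\phi-\phi'}+\inner{g',\phi'-\phi_t}+\inner{g-g',\phi-\phi_t}\\
&\le0+4MT\delta+4M\delta\ \le\ 1/T .
\end{align*}

\emph{Telescoping.} At the point $(f_t,\phi_t)$ the bilinear terms of the update cancel:
\[
\Psi_t(f_t,\phi_t)-\Psi_{t-1}(f_t,\phi_t)=-\inner{c+B^\top\phi_t,f_t}+\inner{Bf_t,\phi_t}=-\inner{c,f_t}.
\]
Hence $\max\Psi_t\le\max\Psi_{t-1}-\inner{c,f_t}+1/T$. Since $x(1-\ln(Mx))\le1/M$ for all $x\ge0$, we have $\max\Psi_0\le16$. It follows that $\max\Psi_T\le17-T\inner{c,\bar f}$.

On the other hand, take $\phi=\mathrm{sign}(B\bar f)$. We have $Bf^*=0$ and $\omega(f^*,\phi)\le16\norm{f^*}_1\ln M$, so
\[
\Psi_T(f^*,\phi)\ge-T\inner{c,f^*}+T\norm{B\bar f}_1-16\norm{f^*}_1\ln M .
\]
Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Rounding to a matching}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
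By \eqref{eq:witness} and Lemma~\ref{lem:frac} with $T=O(h\eta^{-1}\log n)$, we get $J(\bar f)\le-F/2+\eta N/4$. Let $r=\lceil\log_2(12M/\eta)\rceil$. Move each coordinate by at most $2^{-r}$ to a multiple of $2^{-r}$ in $[0,1]$. This changes $J$ by at most $3M2^{-r}\le\eta/4$. So the resulting $f$ has $J(f)\le-F/2+\eta N/2$.

\emph{Removing one bit.} Let $\ell=\lceil40hr/\eta\rceil$. For $j=r,\ldots,1$, let $u=2^{-j}$, and call an arc $a$ \emph{odd} if $f(a)/u$ is odd. Each node pairs up its odd arcs, ignoring their directions and leaving at most one unpaired. This partitions the odd arcs into open and closed trails.

Trails of at most $2\ell$ arcs are left whole. On each longer trail, compute a ruling set of arcs at mutual distance at least $2\ell$, with every arc within distance $O(\ell\log n)$ of the set. This takes $O(\ell\log n)$ rounds deterministically~\cite{AGLP}. Cut the trail on one side of each chosen arc. The resulting \emph{segments} have length $O(\ell\log n)$. There are at most $\norm f_1/u$ odd arcs, and therefore at most $\norm f_1/(u\ell)$ cuts.

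Let $\phi=\mathrm{sign}(Bf)$. Push $u$ units along each segment, in a direction that does not increase $\inner{c+B^\top\phi,f}$. Choosing the directions takes $O(\ell\log n)$ rounds. Every odd arc changes by $\pm u$, so all values become multiples of $2u$ and stay in $[0,1]$.

Let $z$ be the total change of $f$, and consider a node $v$ with $t_v$ cuts. An uncut pair of arcs contributes $0$ to $(Bz)(v)$. A cut pair contributes at most $2u$ in absolute value. An unpaired arc contributes $\pm u$, and it exists only if $(Bf)(v)$ is an odd multiple of $u$. So it cannot by itself reverse the sign of $(Bf)(v)$. Therefore
\[
|(Bf+Bz)(v)|\le|(Bf)(v)|+\phi(v)(Bz)(v)+4ut_v .
\]
Summing over $v$ gives
\[
J(f+z)\le J(f)+\inner{c+B^\top\phi,z}+4\norm f_1/\ell\le J(f)+4\norm f_1/\ell .
\]
While $J(f)\le N$, the ordinary arcs carry at most $2h(J(f)+N)\le4hN$ in total, so $\norm f_1\le5hN$. Each bit then increases $J$ by at most $20hN/\ell\le\eta N/(2r)$. By induction $J(f)\le-F/2+\eta N\le N$ holds throughout. At the end $f\in\{0,1\}^A$.

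\emph{Extracting the walks.} Keep only the arcs with $f(a)=1$. Each node matches as many incoming arcs as possible to distinct outgoing arcs. Starting from each source arc, follow these matches. The resulting walks are arc-disjoint. Let $F'$ be the number of kept source arcs and $\Lambda$ the number of kept ordinary arcs. At most $\norm{Bf}_1$ walks stop at an unmatched incoming arc, and at most $\Lambda/(2h)$ walks contain more than $2h$ ordinary arcs. We abandon both kinds. The other walks end in distinct sink arcs, and their number is at least
\[
F'-\norm{Bf}_1-\Lambda/(2h)=-J(f)\ge F/2-\eta N .
\]
Following and confirming the walks takes $O(h)$ rounds. The whole algorithm takes $\tO(h/\eta)$ rounds.
\end{proof}

\section{Computing Eulerian Orientations}\label{app:euler}

Following the outline of~\cite{RGH}, we alternately remove cycles and bypass nodes of low degree. Pairing tasks replace the cycle covers used there. We need one more known result.

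\begin{fact}[\cite{ALH}]\label{fact:layer}
Let $G_q$ consist of $q\le\poly(n)$ copies of $G$, with the copies of each node joined in a clique. Then $\SQ(G_q)=\tO(\SQ(G))$.
\end{fact}

\begin{lemma}\label{lem:trails}
Suppose the pairs of a pairing task are joined by edge-disjoint trails in which each node occurs at most $q=\tO(1)$ times in total as an interior node. Then the task has quality $\tO(\SQ)$.
\end{lemma}
\begin{proof}
Set aside the first and last edge of each trail. The remaining edges form a graph of maximum degree at most $2q$. Color them properly with $4q$ colors, and lift each edge of color $i$ to the $i$-th copy in $G_{4q}$. The endpoints of the lifted edges of one trail form a connected set, and these sets are disjoint for different trails. Join the ends of each lifted trail through a shortcut given by Fact~\ref{fact:layer}. Projecting to $G$ multiplies the congestion by at most $4q$. Finally, restore the edges that were set aside.
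\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:euler}]
Let $H$ be the input, with $z=\tO(1)$ virtual nodes. Real nodes are initially \emph{live} and are later \emph{retired}. We maintain a multigraph $K$ with even degrees on the live and virtual nodes, initially $K=H$. Its edges are edge-disjoint trails of $H$ whose interior nodes are retired. Each retired node is interior at most $12+z$ times in total. All other edges of $H$ lie on closed trails whose direction has been chosen.

Each end of an edge of $K$ is managed by the real node nearest to that end along the trail, and the two managers share a key. Original edges between virtual nodes have no managers and wait until the end. By Lemma~\ref{lem:trails}, one round of communication along the edges of $K$ is a pairing task of quality $\tO(\SQ)$.

We run $O(\log n)$ stages. A stage with $n'\ge1$ live nodes has three steps.

\emph{Step 1.} A loop or a pair of parallel edges at a live node is a closed trail. The live endpoint with the least identifier directs and removes these trails. Afterwards the subgraph $K'$ induced by the live nodes is simple, and each live node has at most $z$ edges to virtual nodes.

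\emph{Step 2.} Compute a $(\frac12,\psi)$-decomposition of $K'$ by Fact~\ref{fact:cs}(i), or by Fact~\ref{fact:cs}(ii) in the deterministic case. In each cluster, build a BFS tree. Working up from its leaves, set aside tree edges so that the rest of the cluster has even degrees. Pair up the remaining cluster edges at each node. This gives closed trails, which we view as lists whose elements are the pairs. Direct them by list contraction and remove them from $K$.

In each pairing task of this contraction, a node holds no more tokens than its degree in the cluster. Such pairs can be joined inside the cluster with congestion and dilation $\poly(\psi^{-1},\log n)$~\cite{LR}. Replacing each edge of $K'$ by its path from Lemma~\ref{lem:trails} shows that the task has quality $\poly(\psi^{-1},\log n)\cdot\SQ$ in $G$. These paths only need to exist; we do not compute them.

One such pass leaves at most $|E(K')|/2+n'$ edges in $K'$. We make $O(\log n)$ passes, after which $|E(K')|\le3n'$.

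\emph{Step 3.} At least half of the live nodes now have degree at most $12+z$ in $K$. Every such node retires and pairs up its edges. The edges of $K$ thereby form chains, to which we apply list contraction. Closed chains are directed and removed. Each open chain becomes one edge of $K$, and its two managers obtain a common key. The pairing tasks of this step satisfy the hypothesis of Lemma~\ref{lem:trails}.

After the last stage only virtual nodes remain. Direct the loops arbitrarily. For each two virtual nodes, number the edges between them using the BFS tree of $G$. Direct these edges alternately, leaving one undirected if their number is odd. What is left is a graph of size $\tO(1)$ with even degrees. We broadcast it, and all nodes orient it by the same rule. This takes $\tO(D)$ rounds. Undoing the contractions then tells every edge of $H$ its direction.

The decompositions take $\tO(1)$ rounds on $K'$ and have $1/\psi=\tO(1)$ in the randomized case. Both quantities are $n^{o(1)}$ in the deterministic case. This gives the stated bounds.
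\end{proof}

\end{document}
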